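# Eddy viscosity and Gaussian fluctuations for randomly stirred Navier–Stokes equations at critical scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Navier–Stokes equations on the torus in dimensions $d=2,3$, driven by an additive white-in-time force on a shell of wavenumbers $|q|\approx N$. The Reynolds number $\lambda$ of the stirred flow is small but does not depend on $N$, so the scaling is critical. All interactions between large and small scales are retained. As $N\to\infty$, the large scales converge to a deterministic Navier–Stokes flow with viscosity $1+\nu$, where $\nu=\lambda^2/(2d+4)+O(\lambda^4)$ is a convergent power series. This holds for smooth data of any size, for as long as the limit is smooth, and the stochastic solution then stays smooth with probability tending to one. In both dimensions the fluctuations are Gaussian. They solve the linearized equation with a multiplicative gradient noise, although the original force is additive.

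**Keywords:** Navier–Stokes equations, eddy viscosity, critical scaling, Gaussian fluctuations, Wiener chaos

## 1 Introduction

Boussinesq's hypothesis states that small eddies act on the large scales of a fluid as an additional viscosity. For a fluid stirred at a small scale, this viscosity was computed by Kraichnan [20] through a closure, and by Dubrulle and Frisch [11] and Gama, Vergassola and Frisch [16] through formal multiscale expansions. We prove the hypothesis for the Navier–Stokes equations with random shell forcing at a fixed small Reynolds number, and we identify the fluctuations around the limit.

Rigorous results have mostly concerned models in which a prescribed random field $M$ advects the fluid,
$$\partial_t w+w\cdot\nabla w+M\cdot\nabla w+\nabla\pi=\Delta w. \tag{1.1}$$
Debussche and Hofmanová [7] take $M=\varepsilon^{-1}m(t/\varepsilon^2,x/\delta)$ for an Ornstein–Uhlenbeck field $m$. They obtain an enhanced viscosity when $\varepsilon=o(\delta)$, and Gaussian fluctuations when $d=2$ and $\varepsilon=o(\delta^{1+\iota})$. They leave open the critical scaling $\varepsilon=\delta$ and the fluctuations in $d=3$.

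When the eddies belong to the fluid itself, critical scaling cannot be avoided, because viscosity relaxes an eddy of size $\delta$ in time $\delta^2$. The equation for $w$ then also contains the stretching term $w\cdot\nabla M$, which (1.1) omits. This term has size $\delta^{-2}$ and destroys the uniform energy estimate on which the analysis of (1.1) rests. We deal with both difficulties together.

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and let $\Lambda=-\Lambda$ be a finite subset of $\mathbb Z^d\setminus\{0\}$. Set
$$N=\max_{q\in\Lambda}|q|,\qquad \delta=N^{-1},\qquad \sigma=|\Lambda|^{-1/2},\qquad \psi_q=h_qe^{iq\cdot x}.$$
For $d=2$ we take $h_q=iq^\perp/|q|$. For $d=3$ we take unit vectors with $iq\times h_q=|q|h_q$ and $h_{-q}=\bar h_q$, so that the $\psi_q$ are Beltrami waves of one helicity. Let $\beta_q$ be standard complex Brownian motions, independent apart from the relation $\beta_{-q}=\bar\beta_q$. We study
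$$dU+[U\cdot\nabla U+\nabla\pi]\,dt=\Delta U\,dt+\sqrt2\,\lambda N^2\sigma\sum_{q\in\Lambda}\psi_q\,d\beta_q,\qquad \operatorname{div}U=0,\qquad U(0)=u_0. \tag{1.2}$$
The force sustains eddies of size $N^{-1}$ and speed $\lambda N$, so $\lambda$ is their Reynolds number. After parabolic rescaling, (1.2) describes a fluid of unit viscosity in a box of side $2\pi N$, stirred at wavenumber one with a strength independent of $N$.

We let $N\to\infty$ along a sequence of sets $\Lambda$. Put
$$\eta=N\max_{q\ne q'}\frac{\big||q|-|q'|\big|}{|q-q'|},\qquad \varrho=\delta+\sigma^2+\eta+\sigma^2\Big(\sum_{q\ne q'}|q-q'|^{-2}\Big)^{1/2},$$
where $q,q'$ range over $\Lambda$. Given $\kappa>0$, we call the sequence *$\kappa$-admissible* if

- $|\Lambda|\ge N^\kappa$ for large $N$;
- $\varrho=o(\sigma)$;
- the directions $\hat q=q/|q|$ become equidistributed on $\mathbb S^{d-1}$.

The main example is the full lattice sphere $\{q\in\mathbb Z^3:|q|=N\}$, with $N^2$ square-free and $N^2\not\equiv7\pmod 8$. Appendix A verifies this and constructs admissible thin rings in $d=2$.

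We write $U^N$ for the maximal spatially smooth solution of (1.2), $T^N$ for its lifespan, and $P_{\le R}$ for the projection on frequencies $|k|\le R$. The first result is a law of large numbers.

**Theorem 1.1.** *Let $d=2,3$ and $\kappa>0$. There is $\lambda_0=\lambda_0(\kappa)>0$ and a power series in $\lambda^2$, depending only on $d$ and convergent for $\lambda\le\lambda_0$,*
$$\nu=\frac{\lambda^2}{2(d+2)}+O(\lambda^4), \tag{1.3}$$
*with the following property. Let $0<\lambda\le\lambda_0$, and let $u$ be any smooth mean-free solution on $[0,T]\times\mathbb T^d$ of*
$$\partial_tu+u\cdot\nabla u+\nabla\pi=(1+\nu)\Delta u,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1.4}$$
*Then, along every $\kappa$-admissible sequence, $\mathbf P(T^N>T)\to1$ and*
$$P_{\le N/2}U^N\to u\quad\text{in probability in }L^2(0,T;L^2).$$

The threshold $\lambda_0$ does not depend on $u_0$ or $T$. The projection is needed because $U^N$ itself has size $\lambda N$.

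The second result describes the fluctuations. Let $\mathbb P$ be the Leray projection. For a $3$-tensor $B$, write $(B:\nabla u)_i=\sum_{j,l}B_{ijl}\partial_ju_l$.

**Theorem 1.2.** *Under the same assumptions, there are deterministic fields $\bar u^N$, which solve the Navier–Stokes type system (4.1) and converge to $u$ in $C([0,T];H^n)$ for every $n$, such that*
$$|\Lambda|^{1/2}\big(P_{\le N/2}U^N-\bar u^N\big)\to z\quad\text{in law in }L^2(0,T;L^2).$$
*The limit is the Gaussian solution of*
$$dz+\mathbb P[u\cdot\nabla z+z\cdot\nabla u]\,dt=(1+\nu)\Delta z\,dt+\frac{\lambda^2}{d-1}\,\mathbb P(dB:\nabla u),\qquad z(0)=0, \tag{1.5}$$
*where $B$ is a Brownian motion in the symmetric $3$-tensors, with $\mathbb E[B_t\otimes B_t]=t\int_{\mathbb S^{d-1}}\omega^{\otimes6}\,d\omega$ and $d\omega$ the uniform probability measure.*

The trace part of $B$ produces a spatially uniform transport noise. The remaining part is a random, centered version of the anisotropic kinetic alpha effect of Frisch, She and Sulem [14].

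**Remark 1.3.** Our proof needs two restrictions. The number $\lambda_0$ is small, and we make no attempt to obtain a realistic value. The force acts on one shell, and in $d=3$ on one helicity, which makes the self-interaction of the stirred flow a gradient up to a negligible error. The theorems therefore concern a random laminar state and not developed turbulence. They are statements about the full equation (1.2); we make no claim about the reduced model (1.1).

Eddy dissipation for white-in-time transport noise goes back to Galeati [15] and Flandoli and Luo [13]. Agresti [1] treats the three-dimensional velocity equation with such a noise, and Debussche, Hug and Mémin [8] derive transport noise from fast advection. In these works, as in [7], the small scales are prescribed. Debussche and Pappalettera [9] obtain an eddy viscosity from additive noise, in a two-scale system whose small scales are damped by an added friction that tends to infinity. Equation (1.2) has no such friction. Renormalized viscosities are also known for equilibrium fluctuations of truncated equations with an explicit Gaussian invariant measure [6, 19], whereas we follow a large-scale flow of arbitrary size. That forcing along an eigenfunction gives an exact Ornstein–Uhlenbeck solution is well known; see for instance [4]. To our knowledge, Theorems 1.1 and 1.2 are the first rigorous derivation of an eddy viscosity, and of its fluctuations, for the unmodified Navier–Stokes equations with additive noise at a fixed microscopic Reynolds number.

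### 1.1 Strategy of the proof

**Galilean correctors.** Adding a constant velocity to the fluid only sweeps the stirred flow along, and the law of a white-in-time force is not changed by this sweeping. Hence the first correctors are explicit Gaussian fields. As observed formally in [14], there is then no mean effect of first order in the gradient.

**A substitute for the energy estimate.** We split the past noise into the present state of the stirred flow, one further mode per wavevector, and an old remainder. In the Wiener chaos expansion we give these three parts decreasing weights, so the aging of the noise is dissipative. We measure low frequencies in $H^{-1}$ and correct the norm by the solution of a cell problem. The resulting functional controls the linearized equation, stretching included, uniformly in $N$.

The cell problem uses the chaos calculus familiar from [6, 19]. The corrected norm follows the idea of hypocoercivity [10], and the aging identity is of the Lindblad type found in [17].

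**From moments to solutions.** At fixed $\lambda$ our norms allow only finitely many products, so an iteration cannot be summed. As in Hilbert expansions [5], we stop at an approximate solution with a very small residual. We then invert its linearization pathwise, with a polynomial bound, by applying the moment estimate to polynomially many deterministic inputs.

### 1.2 Organization of the paper

Section 2 defines the norms and the correctors. Section 3 solves the cell problem and computes $\nu$. Section 4 treats the macroscopic equations, and Section 5 proves the linear estimate. Section 6 bounds the residual of the two-scale expansion. Section 7 completes both proofs. Appendix A contains the examples.

## 2 Setup

### 2.1 Notation

The torus carries its uniform probability measure. We denote by $H$ the space of mean-free, divergence-free $L^2$ fields, so that $\mathbb P$ projects onto $H$. Spaces are complexified when convenient, repeated spatial indices are summed, and $\langle k\rangle=(1+|k|^2)^{1/2}$. Set
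$$f\odot g=f\otimes g+g\otimes f,\qquad \mathcal B(f,g)=\mathbb P\operatorname{div}(f\odot g).$$
On symmetric matrices, $-\mathbb P\operatorname{div}$ has the symbol $\mathsf b(k)G=-i\mathbb P_kGk$, where $\mathbb P_k$ projects onto $k^\perp$ and $\mathsf b(0)=0$. This symbol is homogeneous of degree one, globally Lipschitz, and smooth away from $0$.

The $\beta_q$ are extended to negative times, and $\mathcal F_t$ is generated by their increments up to time $t$. The norm of $L^2(\Omega\times\mathbb T^d)$ is $\|\cdot\|$. Constants $C$ are absolute. Constants in $\lesssim$ may depend on $u$, $T$ and other fixed parameters, but never on $N$. We always take $N$ large and $\lambda$ below a small absolute constant. Note that $\big||q|-N\big|\le2\eta$ on $\Lambda$.

### 2.2 Weighted chaos norms

Let $\tau_y$ be the measure-preserving map $\beta_q\mapsto e^{iq\cdot y}\beta_q$. A random field $f$ is *stationary* if $f(x)=f(0)\circ\tau_x$. Every $f\in L^2(\Omega\times\mathbb T^d)$ has an orthogonal decomposition $f=\sum_{K\in\mathbb Z^d}f_K$ in which $e^{-iK\cdot x}f_K$ is stationary.

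Let $\mathcal N$ be the operator equal to $n$ on the $n$-th Wiener chaos. For $\theta\ge1$ define
$$\|f\|_\theta^2=\sum_K\langle K\rangle^4\|\theta^{\mathcal N}f_K\|^2.$$
For deterministic $f$ this is the $H^2$ norm, while the oscillations of a stationary field cost nothing. Fourier multipliers commute with both weights.

**Lemma 2.1.** *We have $\|fg\|_\theta\le C\|f\|_{2\theta}\|g\|_{2\theta}$ and $\|f\|_{L^6(\Omega\times\mathbb T^d)}\le C\|f\|_3$.*

*Proof.* Hypercontractivity [18, Chapter 5] gives $\|X_n\|_{L^p}\le(p-1)^{n/2}\|X_n\|_{L^2}$ on the $n$-th chaos, for $p\ge2$. Therefore
$$\|\theta^{\mathcal N}(X_nY_{n'})\|\le(\sqrt3\,\theta)^{n+n'}\|X_n\|\|Y_{n'}\|.$$
Summing with Cauchy–Schwarz gives $\|\theta^{\mathcal N}(XY)\|\le4\|(2\theta)^{\mathcal N}X\|\|(2\theta)^{\mathcal N}Y\|$. Apply this at $x=0$ to $(fg)_K=\sum_{K'}f_{K'}g_{K-K'}$, and use that $\ell^2(\langle K\rangle^4)$ is a convolution algebra for $d\le3$. The second claim follows from $\sqrt5<3$ and $\sum_K\langle K\rangle^{-4}<\infty$. ∎

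### 2.3 Shell fields

A *shell field of size $L$* is a field $\sigma\sum_q\alpha_q\psi_q$ in which each $\alpha_q$ is a Wiener integral against $\beta_q$ and $\mathbb E|\alpha_q|^2\le L^2$. If $f$ has size $1$, then $\partial_jf$ has size $N$ and $(\Delta+N^2)f$ has size $4\eta N$.

**Lemma 2.2.** *Let $f,g$ be shell fields of size $1$ and let $\varphi=e^{ik\cdot x}$. With constants $C_\theta\langle k\rangle^C$,*
$$\big\||\nabla|^{-1}\mathcal B(f,g)\big\|_\theta\lesssim\eta\delta, \tag{2.1}$$
$$\Big\||\nabla|^{-1}\mathbb P\operatorname{div}\Big[\varphi\Big(f\odot g-\int_{\mathbb T^d}f\odot g\Big)\Big]\Big\|_\theta\lesssim\varrho, \tag{2.2}$$
$$\big\||\nabla|^{-1}\mathbb P(\varphi f)\big\|_\theta+\|(1-\mathbb P)(\varphi f)\|_\theta\lesssim\delta. \tag{2.3}$$
*The first term of (2.3) obeys the same bound if $f$ is multiplied by a constant matrix of norm at most one.*

*Proof.* We first show that, with $l=q+q'$,
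$$|\mathsf b(l)(h_q\odot h_{q'})|\le C\big||q|-|q'|\big|\le C\eta\delta|l|. \tag{2.4}$$
For $d=3$, the identity $\operatorname{curl}\psi_q=|q|\psi_q$ gives $\mathcal B(\psi_q,\psi_{q'})=(|q|-|q'|)\mathbb P(\psi_q\times\psi_{q'})$. For $d=2$,
$$\operatorname{curl}\mathcal B(\psi_q,\psi_{q'})=\frac{(q^\perp\cdot q')(|q'|^2-|q|^2)}{|q||q'|}e^{il\cdot x},\qquad |q^\perp\cdot q'|\le|q||l|.$$
This proves the first inequality. The second is the definition of $\eta$, applied to $q$ and $-q'$.

Products $\alpha_q\alpha'_{q'}$ with $l\ne0$ lie in the second chaos and are orthogonal for distinct unordered pairs. So (2.4) implies (2.1).

In (2.2) only terms with $l\ne0$ and $k+l\ne0$ occur. For these, $|l|\le2\langle k\rangle|k+l|$. Since $\mathsf b$ is Lipschitz,
$$|k+l|^{-1}|\mathsf b(k+l)(h_q\odot h_{q'})|\le C\langle k\rangle^2(|l|^{-1}+\eta\delta).$$
Summing the squares with weight $\sigma^4$ gives (2.2). Finally, (2.3) follows from $\langle k+q\rangle^{-1}\le C\delta\langle k\rangle$ and $h_q\cdot(k+q)=h_q\cdot k$. ∎

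By Fourier expansion, the lemma applies to every smooth deterministic $\varphi$.

### 2.4 Ornstein–Uhlenbeck process and Galilean correctors

For a real polynomial $P(a)$ put
$$I_q[P](t)=\sqrt2N\int_{-\infty}^tP(N^2(t-t'))\,e^{-N^2(t-t')}\,d\beta_q(t').$$
Then $\mathbb E\,I_q[P]\overline{I_q[\tilde P]}=2\int_0^\infty P\tilde Pe^{-2a}\,da$. Define
$$M=\lambda N\sigma\sum_qI_q[1]\psi_q,\qquad \chi_j=-\lambda\delta\sigma\sum_qiq_jI_q[a]\psi_q,\qquad \chi_{jl}=-\frac{\lambda\delta^3\sigma}{2}\sum_qq_jq_lI_q[a^2]\psi_q.$$
These are shell fields of sizes $\lambda N$, $\lambda$ and $\lambda\delta$. The noise in (1.2) equals $dM+N^2M\,dt$, and
$$(\partial_t+N^2)\chi_j=-\partial_jM,\qquad(\partial_t+N^2)\chi_{jl}=-\partial_j\chi_l=-\partial_l\chi_j. \tag{2.5}$$

At each time, the variables $\zeta^0_q=I_q[1]$ and $\zeta^1_q=I_q[1-2a]$ are orthonormal. Thus $L^2(\mathcal F_t)$ is a tensor product of three factors: functions of $\zeta^0(t)$, functions of $\zeta^1(t)$, and functions of the independent remainder of the past noise. Let $\mathcal N_0$ and $\mathcal N_1$ count the chaos order in the first two factors. These operators depend on $t$. We call
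$$f^{\rm o}=1_{\{\mathcal N_0=\mathcal N_1=0\}}f$$
the *old part* of $f$.

Two spatial averages will be needed. We have $I_q[a]=\frac12(\zeta_q^0-\zeta_q^1)$ and $\bar h_q\odot h_q=\frac2{d-1}(\mathrm{Id}-\hat q\otimes\hat q)$. Pairing $q$ with $-q$ gives
$$\Xi_j:=\int_{\mathbb T^d}M\odot\chi_j=-\frac{\lambda^2\sigma^2}{d-1}\sum_qq_j\gamma_q(\mathrm{Id}-\hat q\otimes\hat q),\qquad\gamma_q=\operatorname{Im}(\overline{\zeta_q^0}\zeta_q^1). \tag{2.6}$$
Similarly,
$$\Xi_{jl}:=\int_{\mathbb T^d}(\chi_j\odot\chi_l+2M\odot\chi_{jl})=\lambda^2\sigma^2\delta^2\sum_qq_jq_l\big(|I_q[a]|^2-\overline{\zeta_q^0}I_q[a^2]\big)\,\bar h_q\odot h_q.$$
Both terms in the last bracket have old part $1/2$. By independence of the pairs $\{q,-q\}$,
$$\|\Xi_j\|_\theta\lesssim N\sigma,\qquad\mathcal N_1\Xi_j=\Xi_j,\qquad\|\Xi_{jl}\|_\theta\lesssim\sigma,\qquad\Xi_{jl}^{\rm o}=0. \tag{2.7}$$
We abbreviate $\Xi v=\mathbb P\operatorname{div}(v_j\Xi_j)$.

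## 3 Enhanced viscosity

### 3.1 The cell problem

In this section all random variables are functions of $\zeta^0$ alone. Put $m=\delta M$ and $\xi=-i\delta\nabla$, and define
$$S=\mathcal N_0+|\xi|^2,\qquad Af=-\delta\mathcal B(m,f).$$
Multiplication by $m(x)$ is the sum of a creation and an annihilation operator. Hence
$$\|m\odot f\|\le C\lambda\|(1+\mathcal N_0)^{1/2}f\|. \tag{3.1}$$

Both $S$ and $A$ preserve the fields $e^{ik\cdot x}\phi\circ\tau_x$, where $\phi$ is a random vector. We call these fields the *fiber* $p=\delta k$. If $D$ denotes the action of $\xi$ on stationary fields, the operators on this fiber are
$$S(p)=\mathcal N_0+|p+D|^2,\qquad A(p)\phi=\mathsf b(p+D)(m\odot\phi),$$
with $m$ evaluated at $x=0$. These formulas make sense for all $p\in\mathbb R^d$ and without a divergence constraint on $\phi$.

Let $A_+$ be the compression of $A$ to centered variables. On centered variables set $R(p)=(S(p)-A_+(p))^{-1}$. For $v\in\mathbb C^d$ define the mean stress
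$$\Gamma(p)v=\mathbb E[m\odot R(p)A(p)v].$$

**Lemma 3.1.** *For $|p|\le1/2$ the operator $R(p)$ exists, and $S^{1/2}RS^{1/2}$ has norm at most $2$. Moreover,*
$$|\Gamma(p)-\Gamma(0)|\le C\lambda^2|p|,\qquad|\Gamma(0)|\le C\lambda^2\eta\delta.$$

*Proof.* On centered variables, $S(p)\ge1$ and $S(p)$ is comparable to $S(0)$. By (3.1), the operator $S(0)^{-1/2}A_+(p)S(0)^{-1/2}$ has norm and Lipschitz constant in $p$ at most $C\lambda$. The operator $S(0)^{1/2}S(p)^{-1}S(0)^{1/2}$ is bounded and Lipschitz. So the Neumann series for $R$ converges, and
$$\Gamma(p)v=\sum_{j\ge1}\mathbb E\big[m\odot S^{-1}(A_+S^{-1})^{2j-2}Av\big]. \tag{3.2}$$
Terms of odd degree in $m$ vanish. The $j$-th term has Lipschitz constant at most $(C\lambda)^{2j}$, which proves the first bound.

At $p=0$ take $\phi=-\frac12\delta\,v\cdot\nabla m$ with $|v|=1$. Then $Av=2\phi$ and $S\phi=2\phi+O(\lambda\eta\delta)$. By (2.1),
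$$A\phi=\tfrac14\delta^2\,v\cdot\nabla\mathcal B(m,m)=O(\lambda^2\eta\delta).$$
Hence $R(0)A(0)v=\phi+O(\lambda\eta\delta)$. Since $\mathbb E[m\odot\phi]=-\frac12\delta\,v\cdot\nabla\mathbb E[m\otimes m]=0$, the second bound follows. ∎

Define the Fourier multiplier $\Sigma=\Sigma^N$ on $H$ by
$$\Sigma(k)=-|k|^2+1_{\{|k|\le N/2\}}\,\delta^{-1}\mathsf b(k)\Gamma(\delta k).$$
It preserves real fields. By Lemma 3.1,
$$\big|\Sigma(k)+|k|^2\big|\le C\lambda^2|k|^2\le\tfrac12|k|^2. \tag{3.3}$$

On $H$-valued variables, let $P_{\rm s}=1_{\{\mathcal N_0=0\}}P_{\le N/2}$ be the projection on the slow modes. On the fibers $0<|p|\le1/2$ put
$$\ell\phi=\mathsf b(p)\,\mathbb E[m\odot R(p)(\phi-\mathbb E\phi)],$$
and put $\ell=0$ on all other fibers. With $Z=P_{\rm s}+\ell$ we have
$$Z(A-S)=\delta^2\Sigma P_{\rm s}, \tag{3.4}$$
$$\big\||\xi|^{-1}\ell f\big\|\le C\lambda\|(1+S)^{-1/2}f\|. \tag{3.5}$$
To check (3.4), fix a fiber $0<|p|\le1/2$. If $\phi$ is centered, then $\ell(A-S)\phi=-\mathsf b(p)\mathbb E[m\odot\phi]$, which cancels $P_{\rm s}(A-S)\phi$. If $\phi=v$ is deterministic, the left side is $-|p|^2v+\mathsf b(p)\Gamma(p)v$. The bound (3.5) follows from the bound on $R$.

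### 3.2 Limit of the symbol

**Proposition 3.2.** *For every $k\ne0$, $\Sigma^N(k)\to-(1+\nu)|k|^2$ on $k^\perp$, where $\nu$ is a convergent series of the form (1.3).*

*Proof.* *Step 1: Convergence.* Since $\delta^{-1}\Gamma(0)\to0$, it suffices to study $\delta^{-1}(\Gamma(\delta k)-\Gamma(0))$. The Lipschitz bounds for (3.2) allow us to do so term by term.

Expand each $m$ into creation and annihilation operators. The $j$-th term becomes a finite sum, over pairings, of averages over $(q_1,\dots,q_j)\in\Lambda^j$. Each summand is $\lambda^{2j}$ times a contraction of the matrices $h_{q_i}\otimes\bar h_{q_i}$ with factors
$$\mathsf b(p+\delta q_I),\qquad(|I|+|p+\delta q_I|^2)^{-1},\qquad q_I=\sum_{i\in I}q_i,\quad\emptyset\ne I\subset\{1,\dots,j\}.$$
The matrix $h_q\otimes\bar h_q$ is a continuous function of $\hat q$. The difference quotients in $p$ are bounded, and they converge locally uniformly on the set where no $\delta q_I$ vanishes. The complement of this set is null in $(\mathbb S^{d-1})^j$. By equidistribution, each average converges to the spherical integral of the derivative in the direction $k$.

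*Step 2: Isotropy.* It follows that $\lim\delta^{-1}\Gamma(\delta k)v$ is bilinear in $(k,v)$, takes values in symmetric matrices, and is $SO(d)$-equivariant. For $d=3$ it is therefore a combination of $k\odot v$ and $(k\cdot v)\mathrm{Id}$. For $d=2$ the space $k^\perp$ is a line. In both cases the limit of $\Sigma(k)+|k|^2$ on $k^\perp$ is a scalar $-\nu|k|^2$. The number $\nu$ is real because $\Sigma(-k)=\overline{\Sigma(k)}$.

*Step 3: Leading coefficient.* With $h=h_\omega$, the first term of (3.2) becomes
$$\lambda^2\int_{\mathbb S^{d-1}}\bar h\odot\frac{\mathsf b(p+\omega)(h\odot v)}{1+|p+\omega|^2}\,d\omega.$$
Take $v=\mathrm e_2$ and differentiate at $p=0$ in the direction $\mathrm e_1$. The derivative of the fraction is $-\frac i2X$, where
$$X=h_1(\mathrm e_2-2\omega_2\omega)-\omega_1\omega_2h.$$
Apply $\mathsf b(\mathrm e_1)$ and use $\operatorname{Re}(h\otimes\bar h)=(\mathrm{Id}-\omega\otimes\omega)/(d-1)$. The coefficient of $\lambda^2$ in $\nu$ is
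$$\frac12\operatorname{Re}\int(\bar h_2X_1+\bar h_1X_2)\,d\omega=\frac1{2(d-1)}\int(1-\omega_1^2-2\omega_2^2+6\omega_1^2\omega_2^2)\,d\omega=\frac1{2(d+2)},$$
since $\int\omega_1^2\,d\omega=1/d$ and $\int\omega_1^2\omega_2^2\,d\omega=1/(d(d+2))$. ∎

## 4 Limiting and auxiliary equations

The deterministic centering $\bar u=\bar u^N$ and the random correction $z^N$ are defined by
$$\partial_t\bar u+\tfrac12\mathcal B(\bar u,\bar u)=\Sigma\bar u,\qquad\bar u(0)=u_0, \tag{4.1}$$
$$\partial_tz^N+\mathcal B(\bar u,z^N)=\Sigma z^N-\Xi\bar u,\qquad z^N(0)=0. \tag{4.2}$$

**Lemma 4.1.** *For large $N$, (4.1) has a smooth solution on $[0,T]$. Moreover, $\bar u^N\to u$ in $C^1([0,T];H^n)$ for every $n$.*

*Proof.* Let $f=\bar u-u$ and $n\ge2$. By (3.3) and the algebra property of $H^n$, the local solution satisfies
$$\frac d{dt}\|f\|_{H^n}^2\lesssim\|f\|_{H^n}^2+\|f\|_{H^n}^4+\|(\Sigma-(1+\nu)\Delta)u\|_{H^n}^2.$$
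The last term tends to zero uniformly in time, by Proposition 3.2 and (3.3). Gronwall's lemma and continuation give existence and convergence in $C([0,T];H^n)$. The equation then gives convergence of $\partial_t\bar u$. ∎

The Fourier coefficients of $z^N$ lie in the second chaos and are invariant under every $\tau_y$.

**Lemma 4.2.** *For every $n$, uniformly in $t\le T$,*
$$\|z^N\|_{L^2(\Omega;H^n)}\lesssim\sigma,\qquad\|z^N-(z^N)^{\rm o}\|_{L^2(\Omega;H^n)}\lesssim\delta\sigma.$$
*Moreover, $z^N/\sigma$ converges in law in $C([0,T];H^n)$ to the solution of (1.5).*

*Proof.* By (2.6),
$$\Xi\bar u=\frac{\lambda^2\sigma}{d-1}\mathbb P(\dot B^N:\nabla\bar u),\qquad B^N_t=\sigma\sum_q|q|\,\hat q^{\otimes3}\int_0^t\gamma_q(t')\,dt'.$$
Wick's formula gives $\mathbb E[\gamma_q(t)\gamma_q(t')]=\frac12e^{-2N^2|t-t'|}$. The terms $q$ and $-q$ in $B^N$ are equal, and different pairs are independent. By equidistribution, the covariance of $B^N$ converges to that of $B$.

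Hypercontractivity gives $\mathbb E|B^N_t-B^N_{t'}|^4\le C|t-t'|^2$, which implies tightness. Each of the $|\Lambda|/2$ independent summands has fourth moment $O(\sigma^4)$, so Lyapunov's central limit theorem applies. Hence $B^N\to B$ in law in $C([0,T])$.

The field $z^N/\sigma+\frac{\lambda^2}{d-1}\mathbb P(B^N:\nabla\bar u)$ solves the linear equation (4.2) with a force that involves $B^N$ but not $\dot B^N$. By the $H^n$ energy estimate, $z^N/\sigma=\Phi_N(B^N)$, where the $\Phi_N$ are deterministic, uniformly bounded linear maps from $C([0,T])$ to $C([0,T];H^n)$. By Lemma 4.1 and Proposition 3.2, they converge pointwise to the solution map of (1.5) with $B$ replaced by $-B$. This proves the first bound and the convergence in law.

For $t'\le t$, the projection of $\zeta_q^i(t')$ on the span of $\zeta_q^0(t)$ and $\zeta_q^1(t)$ has norm at most $Ce^{-N^2(t-t')/2}$. So the part of $\Xi_j(t')$ which is not old at time $t$ has norm at most $CN\sigma e^{-N^2(t-t')/2}$. The propagator of (4.2) is deterministic and bounded on $H^n$, and Duhamel's formula gives the second bound. ∎

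## 5 Uniform linear estimate

Set
$$\Upsilon=-e^{-N^2t}M(0),\qquad V=\Upsilon+\bar u+\bar u_j\chi_j,$$
$$\mathcal L=\partial_t-\Delta+\mathcal B(M,\cdot),\qquad\mathcal L_V=\mathcal L+\mathcal B(V,\cdot).$$
Here $M(0)$ is the value at $t=0$. The term $\Upsilon$ accounts for the absence of small scales in the initial datum.

At time $t$, we let the operators of Section 3 act on the first tensor factor of $L^2(\mathcal F_t)$ and on $x$. Put
$$\mathcal Z=1_{\{\mathcal N_1=0\}}Z,\qquad J=\langle\xi\rangle/|\xi|.$$
The operator $\ell$ preserves $K$, takes values in $\{\mathcal N_0=0\}$, and leaves the other two factors alone. Hence (3.5) also holds in all the weighted norms below.

For adapted fields on $[0,T]$ define
$$\|r\|_{\mathcal X_\theta}=\Big(\int_0^T\|r\|_\theta^2\,dt\Big)^{1/2}+\delta\sup_{t\le T}\|r\|_\theta,$$
$$\|F\|_{\mathcal Y_\theta}=\delta\Big(\int_0^T\big\||\nabla|^{-1}F\big\|_\theta^2\,dt\Big)^{1/2}+\int_0^T\big\||\nabla|^{-1}\mathcal ZF\big\|_\theta\,dt.$$
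By (3.5), $|\nabla|^{-1}Z|\nabla|$ is bounded and $|\nabla|^{-1}\ell$ has norm at most $C\delta$. Together with Lemma 2.1, this gives
$$\|F\|_{\mathcal Y_\theta}\lesssim\sup_t\big\||\nabla|^{-1}F\big\|_\theta, \tag{5.1}$$
$$\|F\|_{\mathcal Y_\theta}\lesssim\delta\sup_t\|F\|_\theta\quad\text{if }F^{\rm o}=0, \tag{5.2}$$
$$\|\mathcal B(f,g)\|_{\mathcal Y_\theta}\le C\|f\|_{\mathcal X_{2\theta}}\|g\|_{\mathcal X_{2\theta}}. \tag{5.3}$$
For (5.2), note that $F^{\rm o}=0$ implies $\mathcal ZF=1_{\{\mathcal N_1=0\}}\ell F$.

**Proposition 5.1.** *There is an absolute $\mu_0>0$ with the following property. Let $\theta\ge1$ and $\lambda\theta\le\mu_0$. Let $F$ be adapted and $r_0$ be $\mathcal F_0$-measurable, both mean-free and divergence-free. If the right side below is finite, the solution of $\mathcal L_Vr=F$, $r(0)=r_0$, satisfies*
$$\|r\|_{\mathcal X_\theta}\lesssim\delta\|Jr_0\|_{14\theta}+\|F\|_{\mathcal Y_{14\theta}}.$$

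We work in the fast time $s=N^2t$, with the time-dependent norm
$$|f|_s^2=\sum_K\langle K\rangle^4\big\|\theta_s^{\mathcal N}\,5^{\mathcal N_0}\,2^{\mathcal N_1/2}f_K\big\|^2,\qquad\theta_s=\theta\exp(e^{-s}).$$
Its inner product is $(\cdot,\cdot)_s$, and $\|f\|_\theta\le|f|_s\le\|f\|_{14\theta}$. By (3.5), $|J\ell f|_s\le C\lambda|f|_s$. So for either choice $\mathcal T=J$ or $\mathcal T=J(1+\ell)$,
$$\tfrac12|Jf|_s\le|\mathcal Tf|_s\le2|Jf|_s. \tag{5.4}$$

### 5.1 Aging of the noise

**Lemma 5.2.** *Let $f$ be a fixed $H$-valued variable of finite chaos order and bounded frequency, measurable at the fast time $s_0$. For $s\ge s_0$,*
$$\frac d{ds}|\mathcal Tf|_s^2\le-2\operatorname{Re}(\mathcal Tf,\mathcal T\mathcal N_0f)_s+|\mathcal N_0^{1/2}Jf|_s^2-\tfrac18\big|(\mathcal N_1+e^{-s}\mathcal N)^{1/2}Jf\big|_s^2.$$

*Proof.* All operators in the statement preserve $K$, so we may drop the weight $\langle K\rangle^4$. We first hold $\theta_s=\vartheta$ fixed.

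Let $g$ be a first-chaos variable measurable at time $s_0$, and let $\mathcal E(g)$ be its Wick exponential. Let $g^0,g^1\in\mathbb C^\Lambda$ be the coordinates of $g$ along $\zeta^0$ and $\zeta^1$ at time $s$. Differentiating the kernels $e^{-a}$ and $(1-2a)e^{-a}$ gives
$$\dot g^0=-g^0,\qquad\dot g^1=-g^1-2g^0.$$
Wick exponentials factor over the three tensor factors. So for $f=\mathcal E(g)\varphi$ and $\tilde f=\mathcal E(\tilde g)\tilde\varphi$, with $\varphi,\tilde\varphi\in H$,
$$(\mathcal Tf,\mathcal T\tilde f)_s=\big(\mathcal T\mathcal E(g^0)\varphi,\mathcal T\mathcal E(\tilde g^0)\tilde\varphi\big)_s\exp\Big\{\vartheta^2\big(\langle g,\tilde g\rangle-\langle g^0,\tilde g^0\rangle+\langle g^1,\tilde g^1\rangle\big)\Big\}.$$
The first factor depends on $s$ only through $g^0$ and $\tilde g^0$. Identifying the first tensor factors at different times, we have $\frac d{ds}\mathcal E(g^0)=-\mathcal N_0\mathcal E(g^0)$.

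Let $c_q^i$ be the annihilation operator of $\zeta_q^i$, so that $c_q^i\mathcal E(g)=g_q^i\mathcal E(g)$. Differentiation gives the polarized form of
$$\frac d{ds}|\mathcal Tf|_s^2=-2\operatorname{Re}(\mathcal Tf,\mathcal T\mathcal N_0f)_s+2\vartheta^2\sum_q\Big(|\mathcal Tc_q^0f|_s^2-|\mathcal Tc_q^1f|_s^2-2\operatorname{Re}(\mathcal Tc_q^0f,\mathcal Tc_q^1f)_s\Big).$$
Taking Taylor coefficients in $g$ and $\tilde g$, and then using density, extends the integrated identity to all $f$ of finite chaos order.

By Young's inequality and (5.4), the last term is at most
$$6\vartheta^2\sum_q|\mathcal Tc_q^0f|_s^2-\vartheta^2\sum_q|\mathcal Tc_q^1f|_s^2\le\tfrac{24}{25}|\mathcal N_0^{1/2}Jf|_s^2-\tfrac12|\mathcal N_1^{1/2}\mathcal Tf|_s^2.$$
The variation of $\theta_s$ adds $-2e^{-s}|\mathcal N^{1/2}\mathcal Tf|_s^2$. Finally, $\ell$ increases neither $\mathcal N_1$ nor $\mathcal N$, so the lower bound in (5.4) persists with the weight $(\mathcal N_1+e^{-s}\mathcal N)^{1/2}$. ∎

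### 5.2 Proof of Proposition 5.1

We omit the index $s$, and set $\mu=\lambda\theta$ and $\mathcal T=J(1+\ell)$. The equation reads
$$\partial_sr=(A-|\xi|^2)r+\delta^2F',\qquad F'=F-\mathcal B(V,r).$$
Since $SJ^2\ge1+\mathcal N_0$, the dissipation satisfies
$$\mathcal D:=\big|(S+\mathcal N_1+e^{-s}\mathcal N)^{1/2}Jr\big|^2\ge\big|(1+\mathcal N_0+\mathcal N_1+e^{-s}\mathcal N)^{1/2}r\big|^2.$$
In the weighted norm, a creation operator costs an extra factor of at most $14\theta$. The field $m$ involves only $\zeta^0$, the field $\chi_j$ involves only $\zeta^0$ and $\zeta^1$, and $M(0)$ lies in the first chaos. So, as in (3.1),
$$\big||\xi|^{-1}Ar\big|\le C\mu|S^{1/2}Jr|,\qquad\delta\big||\nabla|^{-1}\mathcal B(V,r)\big|\le(C_u\delta+C\mu e^{-s/2})\mathcal D^{1/2}, \tag{5.5}$$
where $C_u$ depends on $u$ but not on $N$.

*Step 1: Coercivity.* By (3.4),
$$(1+\ell)(A-S)=-S+(1-P_{\rm s})A+\delta^2(\Sigma-\Delta)P_{\rm s}.$$
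Apply this to $r$ and pair with $J^2(r+\ell r)$. The main term is $-|S^{1/2}Jr|^2$. There are three other terms.

- We have $|(J\ell r,JSr)|\le C\lambda|r|^2$, because $JS\le1$ on the range of $P_{\rm s}$.
- We have $|(Jr,J(1-P_{\rm s})Ar)|\le C\mu|S^{1/2}Jr|^2$. This follows from (5.5), because $\langle\xi\rangle^2\le5S$ on the range of $1-P_{\rm s}$.
- The term containing $\Sigma-\Delta$ is at most $C\lambda^2|r|^2$, by (3.3).

For small $\mu_0$ we obtain $2\operatorname{Re}(\mathcal Tr,\mathcal T(A-S)r)\le-\frac32|S^{1/2}Jr|^2$. Since $r$ is adapted, Lemma 5.2 and the product rule give
$$\frac d{ds}|\mathcal Tr|^2\le-\tfrac18\mathcal D+2\delta^2\operatorname{Re}(\mathcal Tr,\mathcal TF'). \tag{5.6}$$

*Step 2: The force.* Decompose
$$(1+\ell)F'=(1-P_{\rm s})F'+1_{\{\mathcal N_1\ge1\}}ZF'+\mathcal ZF',$$
and use $\delta^2J=\delta\langle\xi\rangle|\nabla|^{-1}$. The first two pieces lie in subspaces on which $|\langle\xi\rangle\mathcal Tr|$ is at most $C\mathcal D^{1/2}$. On the third piece, $\langle\xi\rangle\le2$. Therefore
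$$\delta^2|(\mathcal Tr,\mathcal TF')|\le C\delta\,\mathcal D^{1/2}\big||\nabla|^{-1}F'\big|+C\delta\,|\mathcal Tr|\,\big||\nabla|^{-1}\mathcal ZF'\big|.$$

*Step 3: Absorption.* Insert this bound and (5.5) into (5.6). For small $\mu_0$ and large $N$, the quantity $\mathcal Q=\delta^2|\mathcal Tr|^2$ satisfies, in the original time,
$$\frac{d\mathcal Q}{dt}+\frac{\mathcal D}{16}\le\big(C_u+CN^2e^{-N^2t}\big)\mathcal Q+C\delta^2\big||\nabla|^{-1}F\big|^2+C\mathcal Q^{1/2}\big||\nabla|^{-1}\mathcal ZF\big|.$$
The coefficient of $\mathcal Q$ has an integral over $[0,T]$ that is bounded uniformly in $N$. Since $\mathcal Q\ge\frac14\delta^2\|r\|_\theta^2$ and $\mathcal D\ge\|r\|_\theta^2$, Gronwall's lemma gives the estimate.

*Step 4: Justification of the computation.* Let $P^{(n)}$ project on chaos orders and frequencies at most $n$. It preserves adaptedness and commutes with $J$ and with the weights. The projected equation is a linear differential equation with bounded coefficients.

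Apply Lemma 5.2 to it with $\mathcal T=J$, and use (5.5) and $\langle\xi\rangle^2\le1+S$. This bounds $\sup_s|Jr|^2+\int\mathcal D\,ds$ uniformly in $n$, with a constant that depends on $N$. A weak limit is an adapted solution with the same bound. It is the only solution in the energy class, because pathwise the equation is linear and parabolic with spatially smooth coefficients.

For this solution, $(1+S)^{1/2}Jr$ is square integrable in time. So is $(1+S)^{-1/2}J$ applied to each of $Sr$, $Ar$ and $F'$. By (3.5), $1+\ell$ is bounded for both norms $|(1+S)^{\pm1/2}J\cdot|$. We may therefore apply Lemma 5.2 and the product rule to $P^{(n)}r$, integrate in time, and let $n\to\infty$. This gives (5.6) in integrated form. ∎

## 6 Second order expansion

The field $U=M+w$ solves (1.2) exactly when $w(0)=u_0-M(0)$ and
$$\operatorname{Res}(w):=\mathcal Lw+\tfrac12\mathcal B(w,w)+F_0=0,\qquad F_0=\tfrac12\mathcal B(M,M)-(\Delta+N^2)M.$$
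For smooth $v,v'\in H$ put
$$E_1v=v+\mathbb P(v_j\chi_j),\qquad E_2(v,v')=\mathbb P(v_jv'_l\chi_{jl}).$$
When $v$ and $v'$ are deterministic and independent of time, define
$$R_1v=\mathcal LE_1v+\Sigma v,\qquad R_2(v,v')=2\mathcal LE_2(v,v')+\mathcal B(E_1v,E_1v')-\mathcal B(v,v').$$

**Lemma 6.1.** *We have $\mathcal ZR_1v=\mathcal Z\Xi v=0$. With constants controlled by fixed Sobolev norms of $v$ and $v'$,*
$$\delta\big\||\nabla|^{-1}(R_1-\Xi)v\big\|_\theta\lesssim\varrho,\qquad\big\||\nabla|^{-1}\big[R_2(v,v')-\mathbb P\operatorname{div}(v_jv'_l\Xi_{jl})\big]\big\|_\theta\lesssim\varrho.$$

*Proof.* *Step 1: Cancellation.* The field $R_1v$ depends only on $\zeta^0$ and $\zeta^1$, so $1_{\{\mathcal N_1=0\}}$ acts on it as $\mathbb E[\,\cdot\,|\zeta^0]$. We have $\mathbb E[\chi_j|\zeta^0]=-\frac12\delta^2\partial_jM$. By (2.5), $\mathbb E[\partial_t\chi_j|\zeta^0]=N^2\,\mathbb E[\chi_j|\zeta^0]$. Thus, with $f=\mathbb E[E_1v|\zeta^0]$,
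$$\mathbb E[\mathcal LE_1v|\zeta^0]=N^2(S-A)f.$$
By (3.4), $\mathcal Z\mathcal LE_1v=-\Sigma P_{\rm s}v$, and so $\mathcal ZR_1v=0$. The identity $\mathcal Z\Xi v=0$ follows from (2.7).

*Step 2: The linear term.* By (2.5), the term $v\cdot\nabla M$ cancels and
$$R_1v=(\Sigma-\Delta)v+\mathbb P\big[M\cdot\nabla v-v_j(\Delta+N^2)\chi_j-2\partial_lv_j\,\partial_l\chi_j-\Delta v_j\,\chi_j\big]+\mathcal B(M,\mathbb P(v_j\chi_j)).$$
The bracket consists of smooth coefficients times shell fields of size $O(N)$. After applying $|\nabla|^{-1}$, the first two terms are therefore $O(1)$, by (3.3) and (2.3). Removing the inner $\mathbb P$ from the last term also costs $O(1)$, by (2.3). Finally, $|\nabla|^{-1}[\mathcal B(M,v_j\chi_j)-\Xi v]$ is $O(N\varrho)$, by (2.2).

*Step 3: The quadratic term.* We discard terms that are $O(\delta)$ after applying $|\nabla|^{-1}$. By (2.3), we may remove the inner projections from the arguments of $\mathcal B$. By (2.5) and (2.3), $2(\partial_t-\Delta)E_2(v,v')$ reduces to $-2\mathbb P(v_jv'_l\partial_j\chi_l)$. The sum $\mathcal B(v,v'_l\chi_l)+\mathcal B(v',v_j\chi_j)$ reduces to the opposite quantity. What remains is
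$$\mathbb P\operatorname{div}\big[v_jv'_l(\chi_j\odot\chi_l+2M\odot\chi_{jl})\big],$$
and (2.2) applies. ∎

We extend $R_1$ and $R_2$ by linearity to fields with random, time-dependent Fourier coefficients, treating those coefficients as constants. If the coefficients are invariant under the $\tau_y$, Lemma 2.1 shows that the two bounds persist, multiplied by the norms of the coefficients. The identity $\mathcal ZR_1v=0$ persists if the coefficients are old, since they then belong to the third tensor factor.

From now on we set
$$v=\bar u+z^N,\qquad\tilde w=E_1v+E_2(v,v),\qquad w^0=\Upsilon+\tilde w,$$
$$y=w^0-V,\qquad r_0=u_0-M(0)-w^0(0).$$

**Proposition 6.2.** *For every fixed $\theta$,*
$$\|\operatorname{Res}(w^0)\|_{\mathcal Y_\theta}+\delta\|Jr_0\|_\theta\lesssim\varrho,\qquad\|y\|_{\mathcal X_\theta}\lesssim\sigma.$$

*Proof.* The bounds for $r_0$ and $y$ follow from (2.3), Lemma 4.2 and $\delta J\le\delta+|\nabla|^{-1}$. By (4.1) and (4.2),
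$$\begin{aligned}\operatorname{Res}(\tilde w)={}&F_0+(R_1-\Xi)\bar u+R_1z^N+\tfrac12R_2(v,v)+\mathbb P(\partial_tv_j\,\chi_j)\\&+\tfrac12\mathcal B(z^N,z^N)+2E_2(\partial_tv,v)+\mathcal B\big(E_1v+\tfrac12E_2(v,v),E_2(v,v)\big).\end{aligned}$$
Also $\partial_tv=-\Xi\bar u+O(1)$, which is $O(N\sigma)$ in every $L^2(\Omega;H^n)$. So the second line is $O(\sigma^2+\delta)$ in $\mathcal Y_\theta$, by (5.1) and (2.3). We treat the first line term by term.

1. The field $F_0$ depends only on $\zeta^0$ and lies in the fiber $p=0$, so $\mathcal ZF_0=0$. By (2.1) and the size of $(\Delta+N^2)M$, we have $\delta\||\nabla|^{-1}F_0\|_\theta\lesssim\eta$.

2. The term $(R_1-\Xi)\bar u$ is $O(\varrho)$ by Lemma 6.1.

3. By Lemma 6.1 and (2.7), $|\nabla|^{-1}R_1$ has size $N\sigma$. The term $R_1(z^N)^{\rm o}$ is annihilated by $\mathcal Z$, so it contributes $\delta\cdot N\sigma\cdot\sigma=\sigma^2$. The term $R_1(z^N-(z^N)^{\rm o})$ contributes $N\sigma\cdot\delta\sigma=\sigma^2$, by (5.1) and Lemma 4.2.

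4. By Lemma 6.1, (2.7), (5.1) and (5.2), $R_2(\bar u,\bar u)$ is $O(\varrho)$. Since $|\nabla|^{-1}R_2$ has size $\sigma$, the difference $R_2(v,v)-R_2(\bar u,\bar u)$ is $O(\sigma^2)$.

5. By (2.3), the last term equals $-\mathbb P((\Xi\bar u)_j\chi_j)$ up to an error $O(\delta)$. The first part of its $\mathcal Y_\theta$ norm is $O(\delta\sigma)$. For the second part we take the conditional expectation given $\zeta^0$. Only the contraction of $\zeta_q^1$ in (2.6) with $\zeta^1_{-q}$ in $\chi_j$ survives. It produces shell fields of size $O(N\sigma^2)$, which contribute $O(\sigma^2)$ by (2.3).

It remains to add the initial layer:
$$\operatorname{Res}(w^0)-\operatorname{Res}(\tilde w)=-(\Delta+N^2)\Upsilon+\mathcal B(M+\tfrac12\Upsilon,\Upsilon)+\mathcal B(\Upsilon,\tilde w).$$
After applying $|\nabla|^{-1}$, this is $O(Ne^{-N^2t})$, where we use (2.1) for the middle term. Its $\mathcal Y_\theta$ norm is therefore $O(\delta)$. ∎

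## 7 Higher order expansion and conclusion

Fix
$$C_0=400,\qquad n=\lceil8C_0/\kappa\rceil,\qquad\lambda_0=\mu_0\,28^{-2n-4},$$
with $\mu_0$ small enough for all earlier requirements on $\lambda$. Then $\sigma^n\le N^{-4C_0}$. One use of (5.3) followed by Proposition 5.1 divides the available weight $\theta$ by $28$. We start from $\theta=28^{2n+4}$ and make at most $2n+1$ such steps. We therefore omit the weight from $\mathcal X$.

### 7.1 An approximate solution

Set $r^0=0$, and for $0\le j<n$ solve
$$\mathcal L_Vr^{j+1}=-\operatorname{Res}(w^0)-\mathcal B(y+\tfrac12r^j,r^j),\qquad r^{j+1}(0)=r_0.$$
For $j\ge1$ put $G_j=\big(y+\frac12(r^j+r^{j-1})\big)\odot(r^j-r^{j-1})$. Then
$$\mathcal L_V(r^{j+1}-r^j)=-\mathbb P\operatorname{div}G_j,\qquad\operatorname{Res}(w^0+r^n)=\mathbb P\operatorname{div}G_n.$$
Propositions 5.1 and 6.2 give, by induction, $\|r^j-r^{j-1}\|_{\mathcal X}\lesssim\varrho\sigma^{j-1}$. With $U^{\rm a}=M+w^0+r^n$ we obtain
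$$\|r^n\|_{\mathcal X}\lesssim\varrho,\qquad\sup_t\|U^{\rm a}\|_\theta\lesssim N,\qquad\sup_t\|G_n\|_3\lesssim N^2\sigma^n, \tag{7.1}$$
where $\theta$ is the weight reached at this stage.

Let $Q_T=[0,T]\times\mathbb T^d$ and
$$\mathcal IG(t)=\int_0^te^{(t-t')\Delta}\mathbb P\operatorname{div}G(t')\,dt'.$$
This operator maps $L^6(Q_T)$ to $C^\alpha(Q_T)$ with $\alpha=1/20$. Indeed, $e^{t\Delta}\mathbb P\operatorname{div}$ maps $L^6$ to $C^{2\alpha}$ with norm $\lesssim t^{-3/4-\alpha}$, which belongs to $L^{6/5}(0,T)$. Regularity in time follows from the same bound and the semigroup property.

The field $U^{\rm a}$ satisfies the mild form of (1.2) with the additional term $\mathcal IG_n$. By Lemma 2.1, $U^{\rm a}\otimes U^{\rm a}\in L^6(Q_T)$, so $U^{\rm a}$ is almost surely continuous. Set $\mathcal Ke=\mathcal I(U^{\rm a}\odot e)$. Then $U^{\rm a}+e$ is a mild solution of (1.2) provided that
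$$(1+\mathcal K)e=-\mathcal I(e\otimes e+G_n). \tag{7.2}$$

### 7.2 A pathwise inverse

**Lemma 7.1.** *With probability tending to one, $1+\mathcal K$ has a right inverse on $C(Q_T;\mathbb R^d)$ of norm at most $N^{C_0+3}$.*

*Proof.* *Step 1: Reduction to finitely many inputs.* By (7.1), Lemma 2.1 and Markov's inequality, $\mathcal K:C(Q_T)\to C^\alpha(Q_T)$ has norm at most $N^2$ with probability tending to one.

Take a smooth nonnegative partition of unity on $Q_T$ at scale $N^{-60}$. Let $\mathcal G$ be the set of its elements multiplied by coordinate vectors. This deterministic set has $O(N^{240})$ members $g$, each with $\sup_t\|g\|_{H^2}\lesssim N^{120}$.

Define $\Pi e=\sum_ge(g)\,g$, where $e(g)$ is the corresponding component of $e$ at a fixed point of the support of $g$. Then $\|e-\Pi e\|_\infty\lesssim N^{-3}\|e\|_{C^\alpha}$. So $(1-\Pi)\mathcal K$ has norm $O(N^{-1})$ on $C(Q_T)$.

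*Step 2: Approximate solution for each input.* For $g\in\mathcal G$, solve with zero initial data
$$\mathcal L_Vb^0=-\mathcal B(U^{\rm a},g),\qquad\mathcal L_Vb^{j+1}=-\mathcal B(y+r^n,b^j),\quad0\le j<n.$$
Proposition 5.1 gives $\|b^j\|_{\mathcal X}\lesssim N^{121}\sigma^j$. Put
$$e_g=g+\sum_{j=0}^nb^j,\qquad G_g=(y+r^n)\odot b^n.$$
Since $U^{\rm a}=M+V+y+r^n$, summing the equations gives
$$(1+\mathcal K)e_g=g+\mathcal IG_g.$$
By Lemma 2.1, the norms of $U^{\rm a}\odot e_g$ and $G_g$ in $L^6(\Omega\times Q_T)$ are $O(N^{123})$ and $O(N^{123}\sigma^n)$. The last identity then gives $\mathbb E\|e_g\|_\infty\lesssim N^{123}$. Sum over $g$ and apply Markov's inequality. With probability tending to one,
$$\sum_g\|e_g\|_\infty\le N^{C_0},\qquad\sum_g\|\mathcal IG_g\|_\infty\le N^{C_0}\sigma^n\le N^{-3C_0}.$$

*Step 3: The inverse.* Let $\mathcal Ve=\sum_ge(g)\,e_g$. This operator has norm at most $N^{C_0}$, and $(1+\mathcal K)\mathcal V=\Pi+O(N^{-3C_0})$. Consequently,
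$$(1+\mathcal K)(1-\mathcal V\mathcal K)=1+(1-\Pi)\mathcal K+O(N^{2-3C_0})=1+O(N^{-1}).$$
A Neumann series gives the right inverse. ∎

### 7.3 Proof of Theorems 1.1 and 1.2

By (7.1), $\|\mathcal IG_n\|_\infty\le N^{-3C_0}$ with probability tending to one. Work on the intersection of this event with that of Lemma 7.1, and let $\mathcal R$ be the right inverse. The map
$$e\mapsto-\mathcal R\,\mathcal I(e\otimes e+G_n)$$
sends the ball of radius $N^{-C_0-4}$ in $C(Q_T)$ to itself, with Lipschitz constant $O(N^{-1})$. Its fixed point solves (7.2).

Thus $U^{\rm a}+e$ is a bounded mild solution of (1.2) on $[0,T]$. Since the datum and the noise are spatially smooth, bounded mild solutions are unique and spatially smooth. Hence $T^N>T$ on this event, and
$$U^N=M+\Upsilon+v+\mathbb P(v_j\chi_j)+E_2(v,v)+r^n+e.$$

The projection $P_{\le N/2}$ annihilates $M+\Upsilon$. The terms $v-P_{\le N/2}v$ and $P_{\le N/2}\mathbb P(v_j\chi_j)$ involve only frequencies $|k|\ge N/3$ of $v$. They are therefore $O(\delta)$ in $L^2(\Omega\times Q_T)$, by Lemmas 4.1 and 4.2. In the same norm, $E_2(v,v)=O(\delta)$ and $r^n=O(\varrho)$. Also $\|e\|_\infty\le\delta$. Since $\delta\le\varrho=o(\sigma)$, we conclude that
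$$\sigma^{-1}\big\|P_{\le N/2}U^N-\bar u^N-z^N\big\|_{L^2(Q_T)}\to0\quad\text{in probability}.$$
Lemmas 4.1 and 4.2 now give both theorems, with $\nu$ from Proposition 3.2. ∎

## Appendix A. Admissible shells

### A.1 Lattice spheres in three dimensions

Let $\Lambda=\{q\in\mathbb Z^3:|q|=N\}$, with $N^2$ square-free and $N^2\not\equiv7\pmod8$. We use three published facts. Duke's theorem [12] states that the directions $\hat q$ become equidistributed. For every $\epsilon>0$, Siegel's bound gives $|\Lambda|\gtrsim_\epsilon N^{1-\epsilon}$, and every plane contains $O_\epsilon(N^\epsilon)$ points of $\Lambda$; see [3, Section 2] for both.

Here $\eta=0$. Slicing by planes gives $|\Lambda|\lesssim N^{1+\epsilon}$, so $\delta=o(\sigma)$. If $q-q'=l\ne0$, then $q$ lies on the plane $2q\cdot l=|l|^2$. Splitting the sum at $|l|=|\Lambda|^{2/3}$, we get
$$\sum_{q\ne q'}|q-q'|^{-2}\lesssim N^\epsilon\sum_{0<|l|\le|\Lambda|^{2/3}}|l|^{-2}+|\Lambda|^{2/3}\lesssim N^\epsilon|\Lambda|^{2/3}=o(|\Lambda|).$$
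Hence $\varrho=o(\sigma)$, and the sequence is $\kappa$-admissible for every $\kappa<1$.

### A.2 Thin rings in two dimensions

A circle carries too few lattice points, so we use points close to it, following the idea of Bambah and Chowla [2]. Identify $\mathbb Z^2$ with $\mathbb Z[i]$. Let $N$ be an integer and $Q=N^{1/10}$. For each primitive lattice vector $a$ with $|a|\le Q$, put
$$x_a=\lfloor N/|a|\rfloor,\qquad y_a=\big\lfloor(N^2/|a|^2-x_a^2)^{1/2}\big\rfloor,\qquad q_a=a(x_a+iy_a).$$
The set $\Lambda=\{q_a\}$ is symmetric, and its largest modulus is $N$.

Since $y_a\le(2N/|a|)^{1/2}$, we have $0\le N^2-|q_a|^2\le|a|^2(2y_a+1)$, and so
$$0\le N-|q_a|\lesssim Q^{3/2}N^{-1/2}.$$
The angle between $q_a$ and $a$ is $O((Q/N)^{1/2})=o(Q^{-2})$. Distinct primitive directions are at least $Q^{-2}$ apart. Hence $|q_a-q_{a'}|\gtrsim NQ^{-2}$ for $a\ne a'$.

Primitive vectors have density $6/\pi^2$ in every sector. So $|\Lambda|\asymp Q^2$, and the directions become equidistributed. Finally,
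$$\sigma\asymp N^{-1/10},\qquad\eta\lesssim Q^{7/2}N^{-1/2}=N^{-3/20},\qquad\sigma^2\Big(\sum_{q\ne q'}|q-q'|^{-2}\Big)^{1/2}\lesssim Q^2/N.$$
The sequence is therefore $\kappa$-admissible for every $\kappa<1/5$.
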